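\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{claim}[prop]{Claim}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}

\begin{document}

\title{Compact ancient solutions of K\"ahler-Ricci flow and non-obtuse simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study compact ancient K\"ahler-Ricci flows with nonnegative bisectional curvature, without assuming $\kappa$-noncollapsing. We show that the backward limit of any such flow on $\CP^n$ is described by a Euclidean simplex with no obtuse dihedral angle, and that every such simplex occurs. This gives a complete classification in complex dimension two. In higher dimensions it classifies the flows which are locally of Type I on the set where the curvature tends to zero.
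\end{abstract}

\maketitle

\section{Introduction}

In this paper an \emph{ancient solution} is a K\"ahler-Ricci flow $\partial_tg=-\Ric$ on a compact complex manifold, defined for all sufficiently negative $t$, with nonnegative bisectional curvature. Deng and Zhu \cite{DZ} proved that the $\kappa$-noncollapsed ones are quotients of products of compact Hermitian symmetric spaces. Li \cite{Li} extended this to complete manifolds (see also \cite{CL,LN}). Without noncollapsing, the classification was known in complex dimension one, where Daskalopoulos, Hamilton and Sesum \cite{DHS} showed that $\CP^1$ carries only the round solution and the King-Rosenau solution. In higher dimensions there are families of collapsed steady solitons on $\C^n$ \cite{AC,CCL}. There are also flows on $\CP^n$ coupled to a $B$-field and a dilaton which resemble the King-Rosenau solution \cite{ABW,BL}. We know of no earlier collapsed ancient solution on $\CP^n$ for $n\ge2$.

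Our results are stated in terms of \emph{weighted simplices}. Such an object is a Euclidean $k$-simplex $P$, $0\le k\le n$, whose vertices $p_0,\dots,p_k$ carry positive integers $m_i$ with $\sum m_i=n+1$. We place $P$ in $\R^k$ so that $\sum m_ip_i=0$. It is \emph{non-obtuse} if all its dihedral angles are at most $\pi/2$. Write $\C^{n+1}=E_0\oplus\dots\oplus E_k$ with $\dim E_i=m_i$, and let $Y_i$ be the holomorphic vector field on $X=\CP^n$ which scales $E_i$. Set
\begin{align}\label{def-H}
V_a=\frac1{n+1}\sum_{i=0}^kp_i^aY_i,\qquad H_P=\sum_{a=1}^kV_a\otimes\overline{V_a},\qquad
X^\circ=\{[z]:z_{E_i}\ne0\text{ for all }i\}.
\end{align}
Solutions on $\CP^n$ are always normalized to become extinct at $t=0$.

\begin{theo}\label{thm-limit}
Let $g(t)$ be any ancient solution on $\CP^n$. There is a non-obtuse weighted simplex $P$, unique up to isometry, such that in suitable homogeneous coordinates $g(t)^{-1}\to H_P$ as $t\to-\infty$. The fields $\sqrt{-1}Y_i$ generate a $k$-torus of isometries of every $g(t)$. Moreover, $R(q,t)\to0$ as $t\to-\infty$ if and only if $q\in X^\circ$.
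\end{theo}

\begin{defi}
An ancient solution is \emph{locally Type I} if $|t|R$ stays bounded, as $t\to-\infty$, on each compact subset of $\{q:\lim_{t\to-\infty}R(q,t)=0\}$.
\end{defi}

\begin{theo}\label{thm-family}
For every non-obtuse weighted simplex $P$ there is a locally Type I ancient solution $g_P(t)$ on $\CP^n$ with backward limit $H_P$. It is unique up to automorphisms of $\CP^n$, and it can be taken invariant under $\prod U(E_i)$.
\end{theo}

\begin{theo}\label{thm-auto}
An ancient solution on $\CP^n$ is locally Type I if $n\le2$, or if $\dim P\ge n-1$.
\end{theo}

A point gives the Fubini-Study solution, and for $n=1$ a segment gives the King-Rosenau solution. The $n$-simplices give a family with $n(n+1)/2$ parameters. These are exactly the ancient solutions on $\CP^n$ whose volume form stays bounded at some point as $t\to-\infty$.

To pass to other manifolds we use Mok's solution of the generalized Frankel conjecture.

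\begin{theo}[\cite{M}]\label{thm-mok}
The universal cover of a compact K\"ahler manifold with nonnegative bisectional curvature splits, holomorphically and isometrically, into a flat $\C^l$, irreducible compact Hermitian symmetric spaces of rank at least two, and projective spaces carrying metrics of nonnegative bisectional curvature.
\end{theo}

\begin{cor}\label{cor-main}
Let $(M,g(t))$ be an ancient solution. Suppose that $\dim_\C M\le2$, or that $g(t)$ is locally Type I. Then its universal cover is a product of a flat $\C^l$, shrinking irreducible compact Hermitian symmetric spaces, and time translates of the solutions $g_P$.
\end{cor}

Thus, up to scaling, the ancient solutions on $\CP^2$ are the Fubini-Study solution, one collapsed $U(2)$-invariant solution, and one solution for each shape of acute or right triangle. Compact $\kappa$-solutions are of Type I \cite{DZ}, so Corollary \ref{cor-main} extends the theorem of Deng and Zhu, which is used in our proof. For $n\ge3$ and $\dim P\le n-2$ we have not been able to remove the locally Type I assumption from the uniqueness statement. We expect that it always holds.

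The backward limit of $g^{-1}$ plays the role of the limit of the pressure function in \cite{DHS}. Cao's Harnack inequality makes $g^{-1}$ plurisubharmonic in space and time, and in Section 2 we use this to produce the fields $V_a$. In Section 3 we construct $g_P$ by flowing toric metrics of the ``squashed'' type considered in \cite{HK}, and we prove uniqueness by a Liouville argument. In Section 4 we prove Theorem \ref{thm-auto} by studying the Hessian of the Ricci potential. For a parallel between polytopes and ancient mean curvature flows, see \cite{BLT}.

\section{Proof of Theorem \ref{thm-limit}}

Put $\tau=-t\ge1$ and write $g_\tau,\omega_\tau$, so that $[\omega_\tau]=2\pi\tau c_1(X)$. Let $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$ and $\Box=\partial_t-\Delta$. We denote by $\nu_\tau$ the conjugate heat kernel measure based at a fixed space-time point. Then $\frac d{d\tau}\int h\,d\nu_\tau=-\int\Box h\,d\nu_\tau$. For a holomorphic vector field $V$ we have $\Box|V|^2=-|\nabla V|^2$.

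\begin{theo}[Cao \cite{Ca}]\label{thm-cao}
On an ancient solution, for every $v\in T^{1,0}X$,
\[
\partial_tR_{i\bar j}+R_{i\bar k}R_{k\bar j}+\nabla_kR_{i\bar j}v^k+\nabla_{\bar k}R_{i\bar j}\bar v^k+R_{i\bar jk\bar l}v^k\bar v^l\ge0.
\]
\end{theo}

Equivalently, $g(\zeta+\bar\zeta)$ is a Griffiths semipositive metric on the pullback of $TX$ to $X\times\{\mathrm{Re}\,\zeta<0\}$. So $\log|\xi|$ is plurisubharmonic (psh) there for every local holomorphic covector or form $\xi$. Taking the trace gives $\partial_tR\ge0$ and $|\partial R(v)|^2\le\partial_tR\cdot\Ric(v,\bar v)$. In particular $g_1\le g_\tau\le e^{C\tau}g_1$.

\subsection{The Ricci potential}
Choose $u_1\ge1$ with $\ddb u_1=\omega_1-\Ric(\omega_1)$, and set
\[
u=u_1+\int_1^\tau sR(\cdot,s)\,ds,\qquad f=1+\frac u\tau,\qquad F=\log\frac{\omega_\tau^n}{\omega_1^n}=\int_1^\tau R(\cdot,s)\,ds.
\]
Then $\ddb u=\omega-\tau\Ric$ and $\Box u=-n$. Since $\int e^F\omega_1^n=C\tau^n$, Jensen's inequality and Fubini's theorem give, for any set $U$ of $g_1$-volume $|U|>0$,
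\begin{align}\label{F-bound}
\frac1{|U|}\int_UF\le n\log\tau+\log\frac C{|U|},\qquad \int_1^Tf\,\frac{d\tau}\tau\le C+\log T+F(\cdot,T).
\end{align}
Part (1) of the next lemma is an analogue of Perelman's estimates for the Ricci potential \cite{ST}.

\begin{lem}\label{lem-f}
\begin{enumerate}
\item $R\le Cf/\tau$ and $|\nabla\sqrt f|\le C/\sqrt\tau$.
\item $\int f\,d\nu_\tau\to n+1$, and $\int f^md\nu_\tau\le C_m$ for all $m$.
\item $d_\tau(q,y)\le C(f(q)+f(y))\sqrt\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
As $R$ decreases in $\tau$, we have $u\ge1+\frac12(\tau^2-1)R$. Also
\[
\int_1^\tau s|\partial R(v)|\,ds\le\Big(\int_1^\tau-s^2\partial_sR\,ds\Big)^{1/2}\Big(\int_1^\tau\Ric(v,\bar v)\,ds\Big)^{1/2}\le C\sqrt u\,|v|_\tau .
\]
This proves (1). It follows that $\Box u^m\ge-C_mu^{m-1}$, which together with $\Box u=-n$ gives (2).

The probability measure $\mu$ proportional to $e^{-f}\omega^n$ satisfies the Poincar\'e inequality with constant $\tau$ \cite{Fu}. Hence Lipschitz functions concentrate exponentially \cite{GM}. If $m$ is a median of $d(q,\cdot)/\sqrt\tau$, then $\mu(B(q,\sqrt\tau))\le Ce^{-cm}$. On the other hand, (1) and volume comparison give
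\[
\tfrac12\le C(1+m)^{2n}e^{Cf(q)}\mu(B(q,\sqrt\tau)).
\]
So $m\le Cf(q)$, and (3) follows.
\end{proof}

By Shi's estimates and \cite[Proposition 1.2]{TY}, each $(y,\tau)$ has a \emph{chart} of size $r=c\sqrt{\tau/f(y,\tau)}$. This is a local biholomorphism $\Phi$ from a fixed ball in $\C^n$, with $\Phi(0)=y$, such that $r^{-2}\Phi^*g_s$ is uniformly equivalent to the Euclidean metric and has bounded derivatives for $\tau\le s\le\tau+r^2$. It need not be injective. Cauchy's estimate gives
\begin{align}\label{cauchy}
|\nabla V|\le C\sqrt{f/\tau}\quad\text{if $V$ is holomorphic and }|V|\le1.
\end{align}

We call $(y_j,\tau_j)$ \emph{central} if $\tau_j\to\infty$ and $f(y_j,\tau_j)$ is bounded. A subsequence of $\tau_j^{-1}\Phi_j^*g_{s\tau_j}$ then converges smoothly to a local flow, which we call a \emph{blow-down}. By the strong maximum principle, the kernel of its Ricci tensor at $s=1$ is parallel and flat. By Lemma \ref{lem-f}, two central sequences with the same times are joined by a chain of boundedly many overlapping charts. Integrating Theorem \ref{thm-cao} along a path, and using $R(v,\bar v,\cdot,\cdot)\le|v|^2\Ric$, we also get for the ordered eigenvalues of $\Ric$
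\begin{align}\label{harnack}
\lambda_i(y,\tau')\le C(A)\lambda_i(q,\tau)\quad\text{if }f(q,\tau),f(y,\tau)\le A,\ \tau'\ge\tfrac32\tau.
\end{align}

\subsection{The backward limit}
The forms $g_\tau^{-1}$ decrease to a semipositive Hermitian form $H$ on $T^*X$, and $H(\xi)$ is psh for holomorphic $\xi$. We view $H$ as a tensor in $TX\otimes\overline{TX}$. A vector has bounded $g_\tau$-norm if and only if it lies in the image of $H$. Let $k$ be the maximal rank of $H$. Until the end of this section, $X^\circ$ denotes the set where the rank is $k$. It has full measure, because $\log\|\Lambda^kH\|$ is quasi-psh. We call a sequence $\tau_j\to\infty$ \emph{good} if $f(q,\tau_j)$ is bounded for some fixed $q\in X^\circ$.

\begin{lem}\label{lem-blowdown}
Let $\tau_j$ be good and $(y_j,\tau_j)$ central. Along a subsequence, $H_j=\tau_j\Phi_j^*H$ converges in $L^1_{loc}$ to $\sum_{a=1}^ke_a\otimes\bar e_a$, where the $e_a$ are parallel orthonormal vector fields of the blow-down. In particular, the Lelong number of $\log\|\Lambda^kH\|$ at $y_j$ tends to zero.
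\end{lem}

\begin{proof}
We first observe the following.
\begin{itemize}
\item[($*$)] Suppose that $z_j$ tends to an interior point of the chart and $H_j(z_j)$ tends to the orthogonal projection onto a $k$-plane in $\ker\Ric$. Then $H_j$ converges in $L^1_{loc}$ to the parallel extension of this projection.
\end{itemize}
Indeed, a parallel unit $(1,0)$-form $\xi$ dual to a vector of the plane is holomorphic. The psh functions $H_j(\xi)$ are at most $1+o(1)$ and tend to $1$ at $z_j$, so they tend to $1$ in $L^1_{loc}$. Since $H\le g^{-1}$ and $\mathrm{rank}\,H\le k$, ($*$) follows.

At a fixed $q\in X^\circ$, covectors $\xi_1,\dots,\xi_k$ which are orthonormal for $H$ become orthonormal for $g_\tau$ as $\tau\to\infty$. The function $\log|\xi_a|^2_\tau$ is convex, decreasing and bounded, so $\tau\Ric(\xi_a,\bar\xi_a)\to0$. Thus ($*$) applies at $q$, and then successively along a chain of charts from $q$ to $y_j$. Finally, for the parallel forms $\xi_a$ dual to $e_a$, the psh functions $\log\det H_j(\xi_a,\bar\xi_b)$ tend to $0$ in $L^1_{loc}$. This gives the last assertion.
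\end{proof}

\begin{prop}\label{prop-hol}
There are commuting holomorphic vector fields $V_1,\dots,V_k$ on $X$ with $H=\sum V_a\otimes\overline{V_a}$.
\end{prop}

\begin{proof}
By (\ref{F-bound}) there are $\tau_j\to\infty$ with
\begin{align}\label{good-seq}
\int_Xf(\cdot,\tau_j)\,\omega_1^n\le C.
\end{align}

\begin{claim}
There is a proper analytic set $Z$ such that, along a subsequence, $f(\cdot,\tau_j)$ is locally uniformly bounded on $X\setminus Z$. Locally on $X\setminus Z$ we have $H=\sum V_a\otimes\overline{V_a}$ with $V_a$ holomorphic.
\end{claim}

The functions $\chi_j=\inf F(\cdot,\tau_j)-F(\cdot,\tau_j)$ are $\Ric(\omega_1)$-psh with supremum $0$, so a subsequence converges in $L^1$. Let $Z$ be the set where the Lelong number of the limit is at least a small constant $\varepsilon(n)$. It is analytic by Siu's theorem. By Skoda's theorem and the semicontinuity theorem of \cite{DK}, $e^{-\chi_j}$ is bounded in $L^{2n}_{loc}(X\setminus Z)$.

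Now $e^{-F}\tr_{g_1}g_\tau$ is the $g_1$-trace of $\Lambda^{n-1}g_\tau^{-1}$. Its logarithm is uniformly quasi-psh, so its supremum is controlled by its integral. Since $\int\tr_{g_1}g_\tau\,\omega_1^n=C\tau$, we get
\begin{align}\label{trace}
\tau_j^{-1}\tr_{g_1}g_{\tau_j}\le Ce^{-\chi_j}.
\end{align}
Lemma \ref{lem-f}(1), (\ref{good-seq}) and Morrey's inequality now bound $f(\cdot,\tau_j)$ locally on $X\setminus Z$. In particular $\tau_j$ is good.

Take charts $\Phi_j$ at a point $y\notin Z$, and let $\iota_j$ be their local inverses at $y$. By (\ref{trace}) and Morrey's inequality, $\iota_j$ is uniformly H\"older on every small coordinate ball about $y$ to which it extends. Hence it extends to a fixed ball $U$, with image in half of the chart. The holomorphic fields $\tau_j^{-1/2}\iota_j^*e_a$ are bounded for $g_{\tau_j}$, hence for $g_1$, and they subconverge to fields $V_a$ on $U$. For $q\in U\cap X^\circ$, ($*$) applies at $z_j=\iota_j(q)$. So $H_j-\sum e_a\otimes\bar e_a$ tends to zero at $z_j$, and $H(q)=\sum V_a\otimes\overline{V_a}(q)$. Two psh functions which agree almost everywhere are equal, and the claim follows.

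The local frames $(V_a)$ are unique up to $U(k)$, so they have unitary monodromy. Where the local monodromy is trivial they extend across $Z$, since they are bounded. As $X$ is simply connected, it suffices to exclude a divisor $D\subset Z$ with nontrivial local monodromy.

Near a generic point of such a $D$, take coordinates $(\zeta,z')$ with $D=\{\zeta=0\}$ and $\zeta$ a rational function. Some unit combination of the $V_a$ has the form $V=\zeta^\alpha W$, with $\alpha\in\R\setminus\mathbb Z$. Here $W$ is a holomorphic combination of $\zeta\partial_\zeta$ and $\partial_{z'}$ whose coefficients do not all vanish at the point. Since $V$ is bounded, either $\alpha>0$, or $-1<\alpha<0$ and $W/\zeta$ is holomorphic and transverse to $D$. In both cases $\log\|\Lambda^kH\|$ has positive Lelong number along $D$. By Lemma \ref{lem-blowdown}, for a good sequence the charts at central points eventually miss all such divisors.

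Suppose $\alpha<0$. Since $|V|_\tau\le1$, an integral curve of $W/\zeta$ contains a path from $D$ to a fixed point of $X\setminus Z$ with $g_\tau$-length at most $C\int_0^1r^{-1-\alpha}dr$. So $D$ contains central points, a contradiction.

Suppose $\alpha>0$. By Fatou's lemma there are $q\in X^\circ$ and $T_j\to\infty$ with $F(q,T_j)\le C\log T_j$. Let $U_j=\{T_j^{-1/\alpha}<|\zeta|<2T_j^{-1/\alpha},\ |z'|<c\}$. By (\ref{F-bound}) there are $\tau_j'\in[\sqrt{T_j},T_j]$ at which both $f(q)$ and the mean of $f$ over $U_j$ are bounded. The $\omega_\tau$-masses of $X$ and of the hypersurfaces $\{\zeta=\mathrm{const}\}$, taken against powers of $\omega_1$, are at most $C\tau$. Hence the means of $|\zeta\partial_\zeta|^2_\tau$ and $|\partial_{z'}|_\tau^2$ over $U_j$ are at most $C\tau$. So we find central points $(y_j,\tau'_j)$ in $U_j$ at which $|V|^2\le C/T_j$. On the other hand, the $V_a$ are single-valued, holomorphic and bounded in the charts at $y_j$. The convergence in Lemma \ref{lem-blowdown} is therefore locally uniform, and $|V|(y_j)\to1$. This is a contradiction.

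Thus the $V_a$ are global. By (\ref{cauchy}), $|[V_a,V_b]|_{g_1}\le C\tau_j^{-1/2}$ at each point of $X\setminus Z$, so they commute.
\end{proof}

Write $V_e=\sum e^aV_a$ and $G_{ab}=g(V_a,\overline{V_b})$. Then $G\le I$, and $G$ increases to $I$ on $X^\circ$. Along a good sequence, the $V_a$ converge to parallel orthonormal fields in every blow-down.

\begin{lem}\label{lem-killing}
After a unitary change of the $V_a$ and a choice of coordinates, $V_a=\sum_{\alpha=0}^n\lambda^a_\alpha z_\alpha\partial_{z_\alpha}$ with $\lambda_\alpha\in\R^k$ and $\sum\lambda_\alpha=0$, and the fields $\sqrt{-1}V_a$ generate isometries.
\end{lem}

\begin{proof}
Regard $\mathfrak a=\mathrm{span}_\C(V_a)$ as a space of commuting traceless matrices. Let $\mathfrak t\subset\mathfrak a$ consist of those with imaginary eigenvalues. We first show that $\dim_\R\mathfrak t\ge k$.

Choose one common eigenvector for each distinct joint eigenvalue $\mu_i\in\mathfrak a^*$. On the projective subspace they span, $V=\sum\mu_i(V)z_i\partial_{z_i}$. Average the restriction of $g_\tau$ over the diagonal torus. The averaged K\"ahler metric is real in the frame $z_i\partial_{z_i}$, so the norm of $\sum\mathrm{Re}\,\mu_i(V)z_i\partial_{z_i}$ is at most that of $V$. By monotone convergence, these fields lie in the image of $H$ at almost every point of the subspace. So they span at most $k$ dimensions, and $\dim_\R\mathfrak t\ge k$.

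Next let $V=V_e\in\mathfrak t$ with $|e|=1$, and put $K=V+\overline V$. We show that $K$ is a Killing field. Take $\tau_j$ as in (\ref{good-seq}). For central $y_j$, the functions $f(\exp(\sqrt{\tau_j}\zeta V)y_j,\tau_j)$ subconverge on $\C$ to a positive function $U$ of at most quadratic growth with $U_{\zeta\bar\zeta}=1$. Hence
\[
U=|\zeta|^2+\mathrm{Re}(B\zeta^2)+\text{affine},\qquad B=\lim V(V(u))(y_j),\quad |B|\le1.
\]

We claim that $B=-1$ for some central sequence. Let $W$ be the nilpotent part of $V$. Let $dm$ be a Fubini-Study measure invariant under the real flow of $V-W$, and put
\[
\phi(\zeta)=\int_Xf(\exp(\sqrt{\tau_j}\zeta W)y,\tau_j)\,dm(y).
\]
For real $\zeta$ we may replace $W$ by $V$, so $\phi\le C$ on $[1,2]$ by Lemma \ref{lem-f}(1). The orbits of $W$ are rational curves of degree at most $n$, and $\ddb f=\omega/\tau-\Ric$. So the Laplacian of the bounded function $\phi$ has total variation at most $C$. By the Riesz representation, the mean of $\phi$ over $[A,2A]$ is at most $C\log A$ for $A\ge2$. Therefore we can choose $y_j$, with $f(y_j)\le C$ independently of $A$, for which $(1+\mathrm{Re}\,B)A^2\le CA$. A diagonal sequence has $B=-1$.

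In a blow-down $V$ is parallel, so $V(V(u))$ is holomorphic, and its modulus is at most $1$. By the maximum principle and a chain of charts, $B=-1$ for every central sequence. Then $U$ is affine and positive on $\R$, hence constant there. So $K(u)=o(\sqrt{\tau_j})$ at central points.

Now put $w=K(u)-\tau\,\dv K$. Direct differentiation gives $\ddb w=L_K\omega$ and $\Box w=0$. We have $w^2\le C\tau f$ everywhere, and $w^2=o(\tau_j)$ at central points. So $\int w^2d\nu_{\tau_j}=o(\tau_j)$ by Lemma \ref{lem-f}(2). But $\Box|\nabla w|^2\le0$, so $\frac d{d\tau}\int w^2d\nu_\tau=2\int|\nabla w|^2d\nu_\tau$ is at least twice the value of $|\nabla w|^2$ at the base point. The base point is arbitrary. Hence $\nabla w=0$, and $K$ is Killing.

It follows that $\mathfrak t$ is diagonalizable and $\mathfrak a=\mathfrak t\oplus\sqrt{-1}\mathfrak t$. The orbits of $\mathfrak t$ are isotropic, so $G$ is real on $\mathfrak t$. We take an orthonormal basis of $\sqrt{-1}\mathfrak t$.
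\end{proof}

For $x\in\R^k$ let $\gamma_x$ be the automorphism $z_\alpha\mapsto e^{\langle\lambda_\alpha,x\rangle/2}z_\alpha$. The moment map is $\theta_a=V_a(u)-\tau\,\dv V_a$. Put $S_a=\ddb\theta_a$, which we identify with the Hermitian endomorphism $\nabla V_a$. Then
\begin{align}\label{theta}
\Box\theta=0,\qquad|\theta|^2\le C\tau f,\qquad\partial_{x_a}\gamma_x^*\theta_b=\gamma_x^*G_{ab},\qquad\partial_{x_a}\gamma_x^*\omega=\gamma_x^*S_a.
\end{align}
At the $\alpha$-th coordinate point, $\theta=(n+1)\tau\lambda_\alpha$. We will use two more facts.
\begin{itemize}
\item[(a)] $S_e$ is nonincreasing along the flow $\gamma_{se}$, because $\nabla_{\overline{V_e}}\nabla V_e=-R(V_e,\overline{V_e})\le0$.
\item[(b)] If $|V_e|\to|e|$ along a sequence of space-time points, then $\nabla V_e\to0$ along it. This is the strong maximum principle for $|V_e|^2\le|e|^2$ in charts of a fixed size.
\end{itemize}

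\subsection{The simplex}
The following lemma is related to results of Berndtsson \cite{Be}.

\begin{lem}\label{lem-OT}
Let $h$ be a smooth semipositively curved metric on the trivial bundle of rank $n$ over the punctured unit disc, with $C^{-1}|\zeta|^C\le h\le C|\zeta|^{-C}$. Let $\mathcal E$ be the module of meromorphic germs $Y$ at $0$ such that $|Y|_h^2|\zeta|^{-2\varepsilon}$ is integrable for some $\varepsilon>0$. Then $\mathcal E$ is free of rank $n$. If $\xi$ is a meromorphic covector with $\xi(\mathcal E)\subset\mathcal O$, then $|\xi|_h=O(|\zeta|^{-\varepsilon})$ for all $\varepsilon>0$.
\end{lem}

\begin{proof}
We have $\zeta^m\mathcal O^n\subset\mathcal E\subset\zeta^{-m}\mathcal O^n$ for some $m$, so $\mathcal E$ is free. We may truncate $\xi$ to a Laurent polynomial. By the Ohsawa-Takegoshi theorem for vector bundles (cf. \cite{GZ}), every unit vector at $\zeta_0$ extends to a holomorphic section $Y$ over the punctured disc with $\int|Y|_h^2|\zeta|^{-2\varepsilon}\le C|\zeta_0|^{-2\varepsilon}$. Then $Y\in\mathcal E$, so $\xi(Y)$ is holomorphic on the disc. It is bounded by $C|\zeta_0|^{-\varepsilon}$ on $|\zeta|=\frac12$, and hence at $\zeta_0$ if $|\zeta_0|<\frac12$.
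\end{proof}

Recall that a convex function which is bounded above by $o(r)$ along one ray is nonincreasing along every parallel ray.

\begin{lem}\label{lem-neck}
$R(q,\tau)\to0$ for every $q\in X^\circ$.
\end{lem}

\begin{proof}
Note that $2u/\tau^2$ is bounded and tends to $\lim R$. By (\ref{F-bound}) this limit vanishes almost everywhere. Choose a closed disc $\iota:\{|\zeta|\le1\}\to X^\circ$ in a projective line, with $\iota(0)=q$, such that $\lim R=0$ almost everywhere on its boundary. Put $s=-\log|\zeta|$ and $v=\zeta\iota'$. Fix $c>0$. By Theorem \ref{thm-cao}, Lemma \ref{lem-OT} applies to the metric $h=g_{1+s/c}$ on $\iota^*TX$.

We claim that $\iota'\in\mathcal E$. Otherwise there is $\xi$ with $\xi(\mathcal E)\subset\mathcal O$ and $\xi(v)=1$. The $V_a$ belong to $\mathcal E$ and are independent at $q$. After subtracting a holomorphic covector, we may therefore assume that $\xi(V_a)=0$, $\xi(v)=1+O(\zeta)$ and $|\xi|_h=O(|\zeta|^{-\varepsilon})$ for all $\varepsilon>0$. The function $\Gamma(s,\tau)=\log\max_{|\zeta|=e^{-s}}|\xi|_\tau$ is convex, and so it is nonincreasing in the direction $(c,1)$. Since $H(\xi)=0$, for a fixed large $s_0$ we get
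\[
\Gamma(s,\tau)\le\Gamma(s_0,\tau/2)\to-\infty,\qquad s_0\le s\le c\tau/2.
\]
Thus $|v|_\tau\to\infty$ uniformly on an annulus of modulus comparable to $\tau$. This is impossible, because the line has area $C\tau$.

By the claim and the Cauchy-Schwarz inequality, the radii of the disc have finite mean $h$-length. On $\{s\ge c\tau\}$ we have $g_\tau\le h$. On $\{s\le c\tau\}$ the area bound shows that the mean $g_\tau$-length is at most $C\sqrt c\,\tau$. Since $\sqrt u$ is uniformly Lipschitz, $\limsup\sqrt{u(q,\tau)}/\tau\le C\sqrt c$. Now let $c\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-limit}]
The case $k=0$ is contained in Lemma \ref{lem-neck}. Let $k\ge1$. A point $q$ lies in $X^\circ$ if and only if the weights $\{\lambda_\alpha:z_\alpha(q)\ne0\}$ affinely span $\R^k$. We claim that $0$ is then interior to their convex hull.

If not, there is $e\ne0$ with $\theta_e\le0$ on the curve $\gamma_{se}q$, $s\ge0$. By Lemma \ref{lem-neck} and (\ref{theta}), $\theta(q)=o(\tau)$. Hence $\int_0^\infty|V_e|^2ds=o(\tau)$, and the part $s\le A\tau$ of the curve has length $o(\tau)$. The $g_1$-speed decays exponentially in $s$, so the rest has length $o(1)$ if $A$ is large. Thus $u=o(\tau^2)$ at the end point, and $\nabla V_e\to0$ there by (\ref{cauchy}). But the end point is a zero of $V_e$ at which $\nabla V_e$ has a fixed nonzero eigenvalue. This proves the claim.

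If there were $k+2$ distinct weights, two $k$-simplices with vertices among the weights would have disjoint interiors. So there are exactly $k+1$. Multiplying them by $n+1$ gives the vertices of a weighted simplex $P$, and $H$ and $X^\circ$ are as in (\ref{def-H}). The tensor $H$ determines $P$ up to $O(k)$. Outside $X^\circ$ some $Y_i$ vanishes with $|\nabla Y_i|\ge1$, so $\lim R>0$ there by (\ref{cauchy}).

It remains to bound the angles when $k\ge2$. We have $Y_i=V_{n_i}$, where $n_i$ is an inner normal of the facet opposite to $p_i$. Let $i\ne j$ and write $n_j=e+cn_i$ with $e\perp n_i$. Let $q$ be a generic point of the totally geodesic subspace $Z_i=\{z_{E_i}=0\}$. The only linear relation among the $V_a(q)$ is $V_{n_i}(q)=0$, so $|V_e|_\tau(q)\to|e|$. By (b), the trace of $\nabla Y_j$ on the normal space of $Z_i$ at $q$ tends to $cm_i$. Under the backward flow of $Y_j$, the point $q$ tends to $Z_i\cap Z_j$, where this trace is $0$. By (a), $c\le0$. Hence $\langle n_i,n_j\rangle\le0$, and $P$ is non-obtuse.
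\end{proof}

\section{Proof of Theorem \ref{thm-family}}

We begin with two lemmas which hold for every ancient solution on $X$.

\begin{lem}\label{lem-S}
$\Ric+S_x\ge0$ for all $x\in P$. In particular, $|S|\le CR$.
\end{lem}

\begin{proof}
Fix $q\in X^\circ$ and let $h(x,\tau)=\gamma_x^*g_\tau$ on $T_qX$. Write $G(x,\tau)$ for the value of $G$ at $(\gamma_xq,\tau)$. By Theorem \ref{thm-cao} and the torus invariance, $\log|\xi|_{h(x,\tau)}$ is convex for every $\xi\in T_q^*X$. For the same reason, Lemma \ref{lem-OT} applies to $h(sx,1+s)$, where $s=-\log|\zeta|$. This metric is rotation invariant, so $\mathcal E$ is generated by monomials. Let $W_x=T_qX\cap\zeta\mathcal E$. Since $S$ and $\Ric$ are bounded, $W_x$ is the space of vectors whose norm decays exponentially in $s$. Covectors annihilating $W_x$ grow subexponentially, by Lemma \ref{lem-OT}.

Let $\Sigma=\{x:W_x\cap\mathrm{span}(V_a)=0\}$. For $x\in\Sigma$ and $e\in\R^k$, there is such a covector with $\xi(V_a)=e^a$. By convexity, for $0\le r<1$,
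\[
|\xi|_{h(r\tau x,\tau)}\le|\xi|_{h(0,(1-r)\tau)}\to|e|.
\]
Since $G\le I$, this gives $G(r\tau x,\tau)\to I$. Then $\theta(\gamma_{\tau x}q)/\tau\to x$ by (\ref{theta}), so $\Sigma\subset P$.

For $x\notin\Sigma$ we have $\det G(\tau x,\tau)\to0$. On the other hand,
\[
\int_{\R^k}\det G(\tau x,\tau)\,dx=\vol(P),\qquad\det G(\tau x,\tau)\le\min\{1,Ce^{C\tau-c\tau|x|}\}.
\]
By dominated convergence, $\Sigma$ has full measure in $P$.

For $x\in\Sigma$, (b) shows that $S\to0$ at $(\gamma_{r\tau x}q,\tau)$ for $0\le r<1$. Integrating in $r$ gives $\log|\xi|_{h(\tau x,\tau)}\le o(\tau)$ for \emph{every} $\xi\in T^*_qX$. So $h(sx,\tau+s)$ is nondecreasing in $s$, and its derivative at $s=0$ is $\Ric+S_x$. The lemma follows by continuity, since $0$ is interior to $P$.
\end{proof}

We say that a tensor is $O_*(\tau^a)$ if its $m$-th covariant derivative is bounded by $C_m\tau^{a-m/2}f^{C_m}$ for every $m\ge0$. Since $S$ solves the Lichnerowicz heat equation, Lemma \ref{lem-S} and interior estimates in charts give
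\begin{align}\label{S-small}
S=O_*(\tau^{-1}),\qquad R(V_a,\cdot,\cdot,\cdot)=O_*(\tau^{-3/2}).
\end{align}

\begin{lem}\label{lem-criterion}
We have $G\to I$ uniformly on $\{f\le\tau^{1/12}\}$, and $\min_{\theta^{-1}(0)}f$ is bounded. If $\max_{\theta^{-1}(0)}f$ is bounded, then the solution is locally Type I.
\end{lem}

\begin{proof}
The function $k-\tr\,G$ is a nonnegative supersolution of the heat equation which tends to $0$ on $X^\circ$. By Lemma \ref{lem-f}(2), for each $\tau$ there is a point with $f\le C$ and $G=I+o(1)$. As $|\nabla G|\le Cf/\tau$, the first assertion follows from Lemma \ref{lem-f}(1) and (3). At that point $|\theta|\le C\sqrt\tau$, so its orbit meets $\theta^{-1}(0)$ within distance $C\sqrt\tau$. This gives the second assertion.

Now let $q$ range over a compact subset of $X^\circ$, so that $\theta(q)=o(\tau)$ uniformly. By Lemma \ref{lem-S}, $G(\gamma_xq,\tau)\ge G(q,\tau/2)\ge\frac12I$ for $|x|\le c\tau$ and large $\tau$. So $q$ is within distance $C|\theta(q)|$ of $\theta^{-1}(0)$, and $f(q)\le C(1+|\theta(q)|^2/\tau)$. Then
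\[
|\partial_\tau\theta(q)|=|\Delta\theta(q)|\le Cf(q)/\tau\le C/\tau+|\theta(q)|/(4\tau).
\]
Hence $\theta(q)=O(\tau^{1/4})$, and $f(q)$ is bounded.
\end{proof}

Define $x=\sum n_i\log|z_{E_i}|^2:X^\circ\to\R^k$, so that $\gamma_{x'}$ translates $x$ by $x'$. Let
\[
N=\prod\mathbb P(E_i),\qquad\Theta_i=m_i\tau+\langle n_i,\theta\rangle.
\]
Thus $N$ is the quotient of $X^\circ$ by the complex torus, and $\Theta_i$ is the moment map of $Y_i$ with minimum zero.

\begin{prop}\label{prop-exist}
For every non-obtuse weighted simplex $P$, there is a locally Type I ancient solution with backward limit $H_P$ which is invariant under $\mathcal U=\prod U(E_i)$.
\end{prop}

\begin{proof}
\emph{Step 1: initial metrics.} Fix $\tau_0$. On $\{\ell_\alpha>0,\ \sum_{\alpha=0}^n\ell_\alpha=(n+1)\tau_0\}$ consider the symplectic potential
\[
v=\tfrac12|\theta|^2+\sum\ell_\alpha\log\ell_\alpha,\qquad\theta=\sum\lambda_\alpha\ell_\alpha,
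\]
where $\lambda_\alpha=p_i/(n+1)$ if $z_\alpha$ is a coordinate of $E_i$. It defines a smooth toric K\"ahler metric in $2\pi\tau_0c_1(X)$ (cf. \cite{Ab}), with $g^{-1}\ge H_P$. Here $|z_\alpha|^2$ is proportional to $\ell_\alpha e^{\langle\lambda_\alpha,\theta\rangle}$. So the K\"ahler potential depends only on the $|z_{E_i}|$, and the metric is $\mathcal U$-invariant.

We check that its bisectional curvature is nonnegative. First let $k=n$. Put $Q=(\langle n_\alpha,n_\beta\rangle)$, $L=\mathrm{diag}(\ell_\alpha)$ and $M=(Q+L)^{-1}$. The matrix $Q+L$ is positive definite with nonpositive off-diagonal entries, so all entries of $M$ are nonnegative. Identify tangent vectors with complex directions $a,b$ in the polytope by means of the Hessian of $v$. The curvature of a toric metric is then
\[
R(a,\bar a,b,\bar b)=v''''(a,\bar a,b,\bar b)-\langle v'''(a,\bar a),v'''(b,\bar b)\rangle-|v'''(a,\bar b)|^2,
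\]
where the inner product is $(v'')^{-1}$. By the Woodbury formula, $\langle d\ell_\alpha,d\ell_\beta\rangle=(L-LML)_{\alpha\beta}$. With $a_\alpha=d\ell_\alpha(a)$ and $b_\alpha=d\ell_\alpha(b)$, we obtain
\[
R(a,\bar a,b,\bar b)=\sum_{\alpha,\beta}\frac{M_{\alpha\beta}}{2\ell_\alpha\ell_\beta}|a_\alpha b_\beta+a_\beta b_\alpha|^2\ge0.
\]
If $k<n$, let $Q$ be the graph Laplacian whose edge weights are $-\langle n_i,n_j\rangle/(m_im_j)$ between coordinates of $E_i$ and $E_j$, and $1/\varepsilon$ inside each $E_i$. It comes from a non-obtuse $n$-simplex. As $\varepsilon\to0$, its inverse on $\{\sum\ell_\alpha=0\}$ tends to the quadratic form $|\theta|^2$. So the inequality passes to the limit.

\emph{Step 2: a uniform estimate.} Run the flow from this metric, for $0<\tau\le\tau_0$. The bisectional curvature stays nonnegative, and $G\le I$ by the maximum principle. By (a), $\nabla Y_i\le1$, and integrating along the flow of $Y_i$ gives $G(n_i,n_i)\le\Theta_i$. By symmetry,
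\[
\omega=\sqrt{-1}\sum G_{ab}\partial x_a\wedge\bar\partial x_b+\sum\Theta_i\omega_{FS,i},
\]
and $G^{-1}$ is the Hessian of a function $\psi(\theta,t)$ with
\[
\partial_t\psi=\log\det D^2\psi-\sum(m_i-1)\log\Theta_i.
\]
For a unit vector $e$ put $\rho=\psi_{ee}$. Then $\rho\ge1$ and $\rho\ge\langle n_i,e\rangle^2/\Theta_i$. Let $\mathcal L=\partial_t-G_{ab}\partial_{\theta_a}\partial_{\theta_b}$. Differentiating the equation twice, we get
\[
\mathcal L\log\rho\le\sum\frac{(m_i-1)\langle n_i,e\rangle^2}{\rho\,\Theta_i^2}\le C\sum(m_i-1)\min\{\Theta_i^{-1},\Theta_i^{-2}\}.
\]
Let $B=1+4\max|n_i|^2$, and define $\eta$ by $\eta(\infty)=0$ and $-\eta'(s)=\min\{1/s,B/s^2\}$. Then $\mathcal L\eta(\Theta_i)=-m_i\eta'-G(n_i,n_i)\eta''$. This is at least $(m_i-1)/\Theta_i$ for $\Theta_i<B$, and at least $B/(2\Theta_i^2)$ for $\Theta_i\ge B$. Initially $\rho=1+\sum\langle n_i,e\rangle^2/\Theta_i$, and on compact time intervals $\rho=O(\sum\Theta_i^{-1})$. The maximum principle gives a constant $A$, independent of $\tau_0$, such that
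\begin{align}\label{G-bound}
e^{-A\sum\eta(\Theta_i)}I\le G\le I.
\end{align}

\emph{Step 3: the limit.} On a compact interval of $\tau\in(0,\infty)$, (\ref{G-bound}) provides a ball of bounded radius with volume bounded below. The total volume is fixed and $\Ric\ge0$. So the diameter is bounded, and all unit balls have volume bounded below. Ni's estimate \cite[Corollary 2.1]{Ni} states that such a volume bound on $[t_0,t]$, together with nonnegative bisectional curvature, implies $R\le C+C/(t-t_0)$. Hence the flows subconverge to an ancient solution as $\tau_0\to\infty$.

The limit manifold is K\"ahler and diffeomorphic to $\CP^n$, hence biholomorphic to it. Since $\CP^n$ and representations of compact groups are rigid, we may assume that $\mathcal U$ and the $V_a$ are the standard ones in the limit. The torus of Theorem \ref{thm-limit} is normalized, hence centralized, by $\mathcal U$. So it lies in the torus generated by the $Y_i$, and (\ref{G-bound}) shows that the backward limit is $H_P$. Finally, $\mathcal U$ is transitive on $\theta^{-1}(0)$, so Lemma \ref{lem-criterion} applies.
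\end{proof}

For uniqueness we compare with the cylinder
\[
\omega^*_\tau=\sqrt{-1}\sum\partial x_a\wedge\bar\partial x_a+\tau\omega_N,\qquad\omega_N=\sum m_i\omega_{FS,i},
\]
on the region $\Omega_\tau=\{|x|\le\tau^{7/12}\}$.

\begin{lem}\label{lem-cyl}
Let $g$ be locally Type I with backward limit $H_P$. After applying an element of $\prod GL(E_i)$, there is $c>0$ such that
\[
\omega=\omega^*+O_*(\tau^{-c}),\qquad\theta=x+O_*(\tau^{1/2-c})\qquad\text{on }\Omega_\tau.
\]
Moreover, $f$ is comparable to $1+|x|^2/\tau$ on $\Omega_\tau$, and $f\ge c\tau^{1/6}$ outside $\Omega_\tau$.
\end{lem}

\begin{proof}
On the compact set $\{x=0\}$ the function $f$ is bounded. Integrating $\partial_\tau G_{ab}=\Ric(V_a,\overline{V_b})$ and $\partial_\tau\theta=-\Delta\theta$ with (\ref{S-small}), we get $G=I+O(\tau^{-1/2})$ and $\theta=O(\log\tau)$ there. Since $G\le I$, we have $f\le C(1+|x|^2/\tau)$. By (\ref{theta}) and (\ref{S-small}),
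\begin{align}\label{translate}
\gamma_{x'}^*g=(1+O(\tau^{-1/4}))g\quad\text{on }\{x=0\},\qquad|x'|\le\tau^{7/12}.
\end{align}
So $\theta=x+O(\log\tau+\tau^{-1/4}|x|)$ on $\Omega_\tau$. The lower bounds for $f$ follow from $|\theta|^2\le C\tau f$ and the monotonicity of $\theta_e$ along $\gamma_{se}$.

Suppose $k<n$. Let $\tau\hat\omega_\tau$ be the K\"ahler quotient metric on $N$ at the level $\theta=0$, so that $[\hat\omega_\tau]=2\pi c_1(N)$. By (\ref{translate}) and Lemma \ref{lem-f}(3), $\hat\omega_\tau$ has bounded diameter. The curvature of the quotient differs from the horizontal curvature of $X$ by terms quadratic in $S$. The level set moves in $x$ with speed $O(1/\tau)$. Hence (\ref{S-small}) gives, with all derivatives,
\begin{align}\label{reduced}
\tau\partial_\tau\hat\omega=\Ric(\hat\omega)-\hat\omega+O(\tau^{-1/2}).
\end{align}
So for any $\tau_j\to\infty$, the flows $s\hat\omega_{s\tau_j}$ subconverge to a compact $\kappa$-solution. By \cite{DZ} the limit is Hermitian symmetric, and it is Einstein because of its K\"ahler class. Compact Hermitian symmetric spaces are rigid as complex manifolds, so the limit is biholomorphic to $N$. Let $d(\tau)$ be the infimum of $\|\hat\omega_\tau-\omega_0\|_{C^{4,1/2}(\omega_0)}$ over the K\"ahler-Einstein metrics $\omega_0\in2\pi c_1(N)$. We have shown that $d(\tau)\to0$.

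The linearization of the normalized flow at $\omega_0$ is $\Delta+1$ on potentials modulo constants. Its kernel is tangent to the family of K\"ahler-Einstein metrics, and the rest of its spectrum is negative. So near this family the exact flow at least halves $d$ in a fixed time $\log A$. Comparing (\ref{reduced}) with the exact flow over that time, we get $d(\tau)\le\frac12d(A\tau)+C\tau^{-1/2}$. Iteration gives $d(\tau)\le C\tau^{-c}$. By (\ref{reduced}), $\hat\omega_\tau$ converges at a polynomial rate to a K\"ahler-Einstein metric. An element of $\prod GL(E_i)$ moves it to $\omega_N$.

For a fixed vector $v$ at a point of $\{x=0\}$, (\ref{S-small}) gives
\[
|\partial_\tau g(V_a,\bar v)|\le C\tau^{-3/2}|v|_\tau\le C\tau^{-3/2}\Big(\sqrt\tau+\sum_b|g(V_b,\bar v)|\Big).
\]
So $g(V_a,\bar v)=O(\log\tau)$. Thus $\omega=\omega^*+O(\tau^{-c})$ on $\{x=0\}$, and by (\ref{translate}) on $\Omega_\tau$. The derivative bounds follow by interpolation in charts, after decreasing $c$.
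\end{proof}

\begin{prop}\label{prop-unique}
Two locally Type I ancient solutions $g,g'$ with the same backward limit differ by an automorphism of $X$.
\end{prop}

\begin{proof}
Normalize both by Lemma \ref{lem-cyl}, with $c$ small and irrational. The function $w=u-u'-\tau\log(\omega^n/\omega'^n)$ satisfies
\begin{align}\label{w-eq}
\ddb w=\omega-\omega',\qquad\partial_tw=\log(\omega^n/\omega'^n),\qquad|w|\le C\tau^2.
\end{align}
It is torus invariant, so on $X^\circ$ it is a function on $\R^k\times N$. Also $\partial_xw=\theta-\theta'$. Hence $w=O_*(\tau^{1-c})$ on $\Omega_\tau$.

\begin{claim}
If $w=O_*(\tau^a)$ on $\Omega_\tau$, with $a<1$ and $a-c\ne0,\frac12$, then $w=w_0+\langle x_0,x\rangle+O_*(\tau^{a-c})$ for some constants $w_0\in\R$ and $x_0\in\R^k$.
\end{claim}

Cut $w$ off where $|x|\sim\tau^{7/12}$, and read $f$ as $1+|x|^2/\tau$ on $\R^k\times N$. The errors from the cutoff are absorbed by powers of $f$. By (\ref{w-eq}) and Lemma \ref{lem-cyl},
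\[
(\partial_t-\Delta_x-\tau^{-1}\Delta_N)w=O_*(\tau^{a-1-c}).
\]
Let $\bar w$ be the mean of $w$ over $N$. The first eigenvalue of $N$ is $1$, so the heat flow from $s$ to $\tau<s$ contracts functions of mean zero on $N$ by a factor $C\tau/s$. Since $a<1$, Duhamel's formula from $s=\infty$ gives $w-\bar w=O_*(\tau^{a-c})$ and $D_x^2\bar w=O_*(\tau^{a-1-c})$. The equation then shows that $\partial_\tau\bar w=O(\tau^{a-1-c})$ and $\partial_\tau D_x\bar w=O(\tau^{a-3/2-c})$ at $x=0$. The claim follows by integration.

Apply the claim repeatedly. When the exponent first drops below $\frac12$, replace $g'$ by $\gamma_{x_0}^*g'$ and subtract from $w$ the function
\[
\int_0^1\langle x_0,\theta'\circ\gamma_{sx_0}\rangle\,ds=\langle x_0,x\rangle+O_*(\tau^{1/2-c}).
\]
This preserves (\ref{w-eq}), and no linear term can appear afterwards. After finitely many steps and subtraction of a constant, $|w|\le C\tau^{-\varepsilon}f^m$ on $\Omega_\tau$. Increasing $m$, this holds on all of $X$, and also with $f'$ in place of $f$. By concavity of $\log\det$, we have $\Delta_gw\le\partial_tw\le\Delta_{g'}w$. So for conjugate heat kernels based at any $(q,s)$,
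\[
\int w\,d\nu_\tau\le w(q,s)\le\int w\,d\nu'_\tau.
\]
Both sides tend to $0$ by Lemma \ref{lem-f}(2). Hence $w=0$.
\end{proof}

Propositions \ref{prop-exist} and \ref{prop-unique} prove Theorem \ref{thm-family}.

\section{Proof of Theorem \ref{thm-auto} and Corollary \ref{cor-main}}

If $k=n$, then $(\tau-1)R\le F$ is locally bounded on $X^\circ$, and the solution is locally Type I. For the other cases we use the tensor $\beta=\nabla_i\nabla_ju$. Since $\Box u$ is constant, commuting derivatives gives
\begin{align}\label{beta}
\Box|\beta|^2=-|D\beta|^2-2\mathcal C(\beta),\qquad\mathcal C(\beta)=R_{i\bar kj\bar l}\beta_{kl}\overline{\beta_{ij}},
\end{align}
where $|D\beta|^2=|\nabla\beta|^2+|\overline\nabla\beta|^2$. Elliptic estimates in charts give $\beta=O_*(1)$. By Lemma \ref{lem-f} and the parabolic Harnack inequality along a chain of charts, for large $\tau$,
\begin{align}\label{nu-lower}
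d\nu_\tau\ge\frac{c(A)}{\vol\,B_\tau(y,\sqrt\tau)}\,d\vol\quad\text{on }\{f\le A\},\qquad\text{if }f(y,\tau)\le A.
\end{align}

\begin{lem}\label{lem-beta}
Suppose that $\mathcal C(\beta)\ge\mathcal C_+-C\tau^{-3/2}f^C$ with $\mathcal C_+\ge0$. Then $\sigma(\tau)=\int(|D\beta|^2+\mathcal C_+)\,d\nu_\tau$ is integrable, and $\int|\beta|^2d\nu_\tau$ has a limit $b$. In every blow-down $\beta$ is parallel, with $|\beta|^2=b$.
\end{lem}

\begin{proof}
Integrate (\ref{beta}) against $\nu_\tau$ and use Lemma \ref{lem-f}(2). The last assertion follows from (\ref{nu-lower}), volume comparison and the derivative bounds for $\beta$.
\end{proof}

We also note that $\tau\partial_\tau f=\tau R+1-f$. This has the following consequence.
\begin{itemize}
\item[(c)] If the scalar curvatures of all blow-downs at $s=1$ have a common bound, then $f(q,\tau)$ is bounded in $\tau$ for some fixed point $q$.
\end{itemize}

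\begin{prop}\label{prop-codim1}
If $k=n-1$, then the solution is locally Type I.
\end{prop}

\begin{proof}
On $\{f\le\tau^{1/12}\}$, let $e$ be a unit vector orthogonal to the $V_a$ and put $\mathcal C_+=R|\beta(e,e)|^2$. Put $\mathcal C_+=0$ elsewhere. By (\ref{S-small}) and Lemma \ref{lem-criterion}, Lemma \ref{lem-beta} applies. Each blow-down splits as $\C^k\times\Sigma$. Since $u$ is torus invariant, we have $\beta(V_a,V_b)=\delta_{ab}$ and $\beta(V_a,e)=0$ there. So $|\beta(e,e)|^2=b-k$.

Suppose $b>k$. Then all blow-downs are flat, and $\min_{\{f\le A\}}R\le C\sigma$ for a large $A$. By (\ref{harnack}), $R(q,\cdot)$ is integrable at the point $q$ of (c). So $H(q)$ has rank $n$, a contradiction.

Hence $b=k$. Consider the surfaces $(N,\hat\omega_{\tau_j})$ obtained by reduction at $\theta=0$, based at minimum points of $f$. Their local limits satisfy $f_{11}=0$ and $f_{1\bar1}=1-K$, where $K\ge0$ is the curvature. If $K=1$ at the base point, the Killing field $J\nabla f$ vanishes there together with its derivative. Then $K\equiv1$, and Myers' theorem bounds the diameters. Otherwise the minimum is nondegenerate. Then the injectivity radius at the base point is bounded below, since a short loop would give two nearby critical points in a chart. The area is fixed, and a complete noncompact limit with $K\ge0$ would have infinite area. So the diameters are again bounded. Thus $f$ is bounded on $\theta^{-1}(0)$, and Lemma \ref{lem-criterion} applies.
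\end{proof}

\begin{prop}\label{prop-surface}
If $n=2$ and $k=0$, then $g$ is the Fubini-Study solution.
\end{prop}

\begin{proof}
In dimension two every symmetric $2$-tensor is a symmetric product of two vectors. So $\mathcal C$ is a nonnegative Hermitian form, and Lemma \ref{lem-beta} applies with $\mathcal C_+=\mathcal C(\beta)$. If $b=0$, then $\beta\equiv0$ by (\ref{beta}). Then $g_\tau$ is a K\"ahler-Ricci soliton, and it is Fubini-Study by \cite{TZ}. We assume $b>0$ and show that $H\ne0$, which is a contradiction.

Take blow-downs at minimum points $y_j$ of $f$. The real Hessian of $f$ is nonnegative there, so the singular values of $\beta$ on the flat factor are at most $1$. A parallel $\beta$ is supported on the flat factor. So either the blow-down is flat, or it is $\C\times\Sigma$ with $\Sigma$ positively curved, $\beta$ of rank one, and $b\le1$.

\begin{claim}\label{claim-flat}
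If the blow-down is flat, then $b=2$. Moreover, in linear coordinates with $\beta=\sum dz_i^2$, the local deck transformations converge to a group containing all imaginary translations.
\end{claim}

Rescale so that $\tau_j=1$. The exponential maps at $y_j$ give a flat limit on all of $\C^2$. There $f$ is a quadratic polynomial whose minimum set is a real subspace $\Pi$. Its dimension $d\le2$ is the number of singular values of $\beta$ equal to $1$.

On $\{f\le\min f+1\}$, require $\nabla f$ to be orthogonal to those eigenspaces of $\nabla^2f$ whose eigenvalues do not tend to zero. By the implicit function theorem and Lemma \ref{lem-f}(3), this defines a closed $d$-dimensional submanifold $Z_j$ whose lift converges smoothly to $\Pi$. For fixed $A$ and large $j$, its normal tube of radius $A$ is embedded. Indeed, two normal geodesics with a common end point lift to two such geodesics normal to the lift of $Z_j$, and these must coincide. Hence
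\begin{align}\label{tube}
\vol\,B(y_j,2A)\ge cA^{4-d}\vol(Z_j)\quad\text{for large }A.
\end{align}

Let $\ell_j=(\max R)^{-1/2}\le1$, and let $D_j$ be the largest distance from $y_j$. Then $D_j\to\infty$, and $D_j\ge c/\ell_j$ by Lemma \ref{lem-f}(1). The total volume is fixed. So volume comparison about a farthest point gives
\begin{align}\label{yau}
\vol\,B(y_j,2A)\le CA/D_j\le CA\ell_j.
\end{align}
An ancient solution of complex dimension two has nonnegative curvature operator \cite[Lemma 4.6]{CL}. The holonomy here is $U(2)$, so the strong maximum principle makes the sectional curvature positive. By Klingenberg's theorem, the injectivity radius is at least $c\ell_j$.

If $d=0$, then (\ref{tube}) contradicts $D_j\to\infty$ in (\ref{yau}). If $d=1$, then $\vol(Z_j)\ge c\ell_j$, and we get $A^3\le CA$ for all large $A$. So $d=2$ and $b=2$. If $Z_j$ had diameter at least $\varepsilon$, then $\vol(Z_j)\ge c\varepsilon\ell_j$ and $\varepsilon A^2\le CA$, which is also impossible. So the limit of the deck transformations acts transitively on $\Pi=\sqrt{-1}\R^2$. It is a closed group of holomorphic Euclidean motions preserving $\Pi$, so it contains the translations of $\Pi$. This proves the claim.

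\emph{Case 1: $b=2$.} All blow-downs are flat. Let $q$ be as in (c), and put $a(\tau)=R(q,\tau)$. We claim that for large $\tau$,
\begin{align}\label{recursion}
a(2\tau)\le a(8\tau)+\tfrac18a(\tau)+\frac C\tau\int_\tau^{9\tau}\sigma.
\end{align}
Suppose that this fails at $\tau_j\to\infty$ with $C=j$. Divide the rescaled curvature tensors by $\tau_ja(\tau_j)$. By (\ref{harnack}), they subconverge for $\frac32\le s\le9$ to a tensor $\bar R$ on $\C^2$ which solves the heat equation and the second Bianchi identity. By (\ref{nu-lower}), $\sum\bar R_{i\bar ki\bar k}=0$. By Claim \ref{claim-flat}, $\partial_m\bar R=\partial_{\bar m}\bar R$. So the Bianchi identity makes $\partial_m\bar R_{i\bar jk\bar l}$ symmetric in all five indices. Hence the scalar curvature $\sum\bar R_{i\bar ik\bar k}$ is constant in space, and then in time. This contradicts the failure of (\ref{recursion}).

Since $\tau a(\tau)$ is bounded and $\sigma$ is integrable, integrating (\ref{recursion}) gives $(\frac12-\frac18-\frac18)\int^Ta\le C$ for all $T$. So $H(q)$ has rank two.

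\emph{Case 2: $0<b\le1$.} No blow-down is flat. On $\C\times\Sigma$ we have $f=\min f+f_\C+f_\Sigma$, where $f_\C$ is a nonnegative quadratic form and $f_\Sigma$ is a soliton potential vanishing at the base point. The soliton identities for the curvature $K$ of $\Sigma$ read
\[
K=K_0e^{f_\Sigma},\qquad K+|\nabla f_\Sigma|^2=K_0+f_\Sigma .
\]
They persist along chains of charts. We have $c\le K_0\le1$, as otherwise there would be a flat blow-down. Therefore $c\le K\le C$ and $f\le C(1+|\nabla f_\C|^2)$, with constants independent of the blow-down.

Now fix a large $\tau$ and rescale it to $1$. On $\{f\le A\}$ choose unitary frames $e_1,e_2$ which diagonalize $\beta$, with $|\beta_{11}|^2=b+o(1)$ and $\beta_{22}=o(1)$. They span smooth line bundles $L_1,L_2$ whose second fundamental forms are $O(E)$, where $E=|D\beta|$. Let $\omega_L$ be the $L_1$-part of $\omega$, and put $\Lambda=\Ric(e_1,\bar e_1)$. Let $\chi$ be a cutoff function of $|f_1|^2$, equal to $1$ near $0$. For large $A$ it has compact support in $\{f<A\}$. Since $f_{12}=0$ and $|f_{1\bar2}|=|R_{1\bar2}|\le C\sqrt\Lambda$,
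\[
d\omega_L=O(E),\qquad d\chi\wedge\omega_L=O(E+\sqrt\Lambda).
\]
The component $\beta_{ii}$ is a section of $L_i^{-2}$ with derivative $O(E)$, and $L_i$ has curvature $R(\cdot,\cdot,e_i,\bar e_i)+O(E^2)$. So $|\beta_{ii}|^2R(\cdot,\cdot,e_i,\bar e_i)$ is a constant multiple of $d\,\mathrm{Im}\langle D\beta_{ii},\beta_{ii}\rangle$, up to $O(E^2)$. We wedge with $\chi^2\omega_L$ and integrate by parts. Since $R_{2\bar22\bar2}\ge c$, we get
\[
\int\chi^2\big(R_{1\bar12\bar2}+|\beta_{22}|^2\big)\le C\int_{\{f\le A\}}\big(E^2+\chi E\sqrt\Lambda\big).
\]
Also $R_{1\bar11\bar1}\le C(\mathcal C(\beta)+|\beta_{22}|^2)$, because $\mathcal C$ is a nonnegative form. Hence
\[
\int\chi^2\Lambda\le C\int_{\{f\le A\}}\big(E^2+\mathcal C(\beta)\big).
\]
We undo the rescaling and use (\ref{nu-lower}) and (\ref{harnack}). At the point $q$ of (c), the eigenvalues of $\Ric$ satisfy $\lambda_1(q,2\tau)\le C\sigma(\tau)$ and $c\le\tau\lambda_2(q,\tau)\le C$.

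In a unitary frame at $q$ moving by Uhlenbeck's trick, $\Ric$ is a matrix $B(\tau)$, which is nonincreasing by Theorem \ref{thm-cao}. Fixed covectors solve $\xi'=-\frac12B\xi$. The numbers $a_j=2^j\lambda_1(q,2^j)$ are summable. On $[2^j,2^{j+1}]$, in an eigenbasis of $B(2^j)$,
\[
\tau B_{11}\le Ca_j,\qquad\tau|B_{12}|\le C\sqrt{a_j},\qquad c\le\tau B_{22}\le C.
\]
Start $\xi$ in the first eigenspace at a large time $2^{j_0}$. Let $\phi_j$ be its angle with the first eigenspace at time $2^j$. Then $\phi_{j+1}\le(1-c)\phi_j+C\sqrt{a_j}$, so $\sum\phi_j^2<\infty$. On the $j$-th interval $\log|\xi|$ drops by at most $C(a_j+\phi_j^2)$. Hence $H(\xi)>0$.
\end{proof}

Propositions \ref{prop-codim1} and \ref{prop-surface}, together with the case $k=n$, prove Theorem \ref{thm-auto}.

\begin{proof}[Proof of Corollary \ref{cor-main}]
The holonomy is constant along the flow \cite{Ko}. So the splitting of Theorem \ref{thm-mok} does not depend on time, and each factor evolves by the K\"ahler-Ricci flow. The set where $R\to0$ is the product of the corresponding sets of the factors, and each of these is nonempty. So if $g$ is locally Type I, then so is each projective factor. If $\dim_\C M\le2$, this holds by Theorem \ref{thm-auto}. The corollary now follows from Theorems \ref{thm-limit} and \ref{thm-family}.
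\end{proof}

\end{document}
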